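\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\iu}{\mathbf{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Exact Growth of Gromov--Witten Invariants]{Conformal Welding and the Exact Growth of Gromov--Witten Invariants of del Pezzo Surfaces}
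\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the exponential growth constant of Kontsevich's numbers of rational plane curves. It is given by the constant term at infinity of the Riemann map onto an explicit circular-arc quadrilateral. The prevertices of the same map give the leading coefficient of the large-degree asymptotics in every genus. These results come from a global mirror theorem. For every del Pezzo surface we parametrize the whole real domain of convergence of the genus-zero potential, and compute the potential there, by welding two slit planes along the mirror map of the small quantum cohomology. The proof rests on a Loewner equation contained in the WDVV equations.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a del Pezzo surface. Put $c=c_1(X)$ and $k=c\cdot c$. For a curve class $\beta$ we always write $d=c\cdot\beta$, and we denote by $N_\beta$ the genus-zero Gromov--Witten (GW) invariant of class $\beta$ with $d-1$ point insertions. The quantum part of the genus-zero potential is
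\begin{equation}\label{eq:Phi}
 \Phi(\delta,s)=\sum_\beta N_\beta\,e^{\delta\cdot\beta}\frac{s^{d-1}}{(d-1)!},
 \qquad \delta\in H^2(X,\R).
\end{equation}
Let $\rho(\delta)$ be its radius of convergence in $s$. Since $\rho(\delta+zc)=e^{-z}\rho(\delta)$, knowing the function $\rho$ is the same as knowing the convex set
\[
 \D=\{\delta\in H^2(X,\R):\rho(\delta)>1\}.
\]
This set records how fast the numbers of rational curves on $X$ grow.

For $X=\PP^2$, let $N_{g,n}$ be the number of irreducible curves of genus $g$ and degree $n$ through $3n-1+g$ general points. Di Francesco and Itzykson \cite{DI} predicted its behavior for large $n$; see \cite{Zi} for the history. The prediction was established by Tian and Wei \cite{TW} for $g\leq1$ and by Guo, Tian and Xu \cite{GTX} for $g\geq2$. By the main theorem of \cite{GTX}, there are real constants $x_0$ and $A>0$ such that
\begin{equation}\label{eq:GTX}
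 \frac{N_{g,n}}{(3n-1+g)!}\sim a_g\,e^{-nx_0}n^{(5g-7)/2}\qquad(n\to\infty),
\end{equation}
where
\[
 a_0=\frac{A}{8\sqrt\pi},\qquad a_1=\frac1{48},\qquad
 a_g=\frac{\int_{\overline{\mathcal M}_{g,3g-3}}\psi_1^2\cdots\psi_{3g-3}^2}
 {(3g-3)!\,\Gamma\bigl(\frac{5g-5}2\bigr)\,A^{g-1}}\quad(g\geq2).
\]
Here $x_0$ is the abscissa of convergence of $F(z)=\sum_nN_{0,n}e^{nz}/(3n-1)!$, and
\begin{equation}\label{eq:A}
 A=4\sqrt{2\mathcal X/3},\qquad
 \mathcal X=\bigl(6F-33F'+54F''+(F'')^2\bigr)(x_0).
\end{equation}
Thus $x_0$ and $A$ are defined through the very series whose growth they describe. To our knowledge they have only been estimated or computed numerically \cite{DI,Gu,TW,GTX}. The difficulty is that $F$ is governed by a Painlev\'e VI transcendent \cite{Du1,Ma}, and $x_0$ is a movable singularity of the differential equation for $F$. In this paper we identify both constants. We also describe $\D$ for every del Pezzo surface.

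\subsection{Main theorems}

Write $\iu=\sqrt{-1}$ and let $\HH$ be the upper half-plane. Consider the domain
\[
 \Omega_9=\{\Im T<0,\ |T|>1\}\cup
 \Bigl\{\Re T>0,\ 0\leq\Im T<\tfrac32,\ |T|>1,\ \bigl|T-\tfrac{3\iu}2\bigr|>\tfrac12\Bigr\}.
\]
It is bounded by two horizontal rays and two circular arcs. Its finite vertices are $-1$, $\iu$ and $\frac{1+3\iu}2$. Put $h_9=\frac32$.

For $k=5,6,8$, let $\Omega_k$ be obtained from
\[
 \{\Im T<0\}\cup\{\Re T>0,\ 0\leq\Im T<\tfrac k2\}
\]
by removing the closed discs with diameters $[0,2\iu]$ and $[2\iu,\frac{k\iu}2]$. Its finite vertices are $0$, $2\iu$ and $\frac{k\iu}2$. Put $h_k=\frac k2$.

Let $f_k:\HH\to\Omega_k$ be a conformal bijection with $f_k(\infty)=\infty$, and let $w_1>w_2>w_3$ be the preimages of the finite vertices. We make $f_k$ unique by requiring that $f_k(w)\sim-h_kw/\pi$ as $w\to+\infty$ and that
\begin{equation}\label{eq:centering}
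 w_1+2w_2+w_3=0\quad(k=9),\qquad w_2+w_3=0\quad(k=5,6,8).
\end{equation}
Set
\begin{equation}\label{eq:Ck}
 C_k=\lim_{w\to+\infty}\Bigl(\frac{\pi}{h_k}f_k(w)+w-\log w\Bigr).
\end{equation}
The proof below shows that this normalization is possible and that the limit exists.

\begin{theorem}\label{thm:main}
Let $X$ be $\PP^2$, $\PP^1\times\PP^1$, or the del Pezzo surface of degree $6$ or $5$. Then
\begin{equation}\label{eq:rho}
 \rho(0)=k\,e^{\frac12-C_k}.
\end{equation}
For the plane, the two constants in \eqref{eq:GTX} are
\begin{equation}\label{eq:x0}
 x_0=\frac32+6\log3-3C_9,\qquad A=3\sqrt6\,(w_1-w_3).
\end{equation}
\end{theorem}

The second theorem covers all del Pezzo surfaces and all $\delta$. Its only input is the small quantum cohomology, which involves finitely many GW invariants. Fix $\delta_0\in H^2(X,\R)$ with $c\cdot\delta_0=0$, and let $\E_0$ be small quantum multiplication by $c$ at $\delta_0$. In Lemma~\ref{lem:periods} a linear Fuchsian system attaches to $\E_0$ four functions of a variable $x$:
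\begin{itemize}
\item the rational function $G_0=\int_X(x-\E_0)^{-1}\one$;
\item the regularized quantum period $\varphi_0=x^{-1}+O(x^{-3})$;
\item the mirror map $\tau_0=k\log x+O(x^{-1})$, which satisfies $\tau_0'=G_0/\varphi_0^2$;
\item a cohomology-valued function $\Psi_0$.
\end{itemize}
We shall see that $\E_0$ has a real eigenvalue. If $u=u(\delta_0)$ is the largest one, then $\tau_0$ is real analytic on $(u,\infty)$ with positive derivative.

For $\xi>u$, take an \emph{inner sheet} $\CC\setminus[\xi,\infty)$ with coordinate $x$ and an \emph{outer sheet} $\CC\setminus[\tau_0(\xi),\infty)$ with coordinate $\zeta$. Glue the upper edge of each slit to the lower edge of the other by $\zeta=\tau_0(x)$. The result, including the common tip $\xi$ of the slits, is a simply connected Riemann surface $\Sigma_\xi$.

\begin{theorem}\label{thm:welding}
Let $X$ be any del Pezzo surface. For $\delta_0$ and $\xi$ as above, there is a unique biholomorphism $\Lambda:\Sigma_\xi\to\CC$ such that
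\begin{equation}\label{eq:normalization}
 \Lambda(\xi)+\sum_{x\in\CC}\ord_x(G_0)\,\Lambda(x)=k
\end{equation}
and such that, for some constant $C$,
\begin{equation}\label{eq:outer}
 \zeta=k\log\Lambda-\Lambda-C+o(1)\qquad\text{as }\zeta\to-\infty\text{ on the outer sheet.}
\end{equation}
The function
\[
 M=\Bigl(\frac{(\Lambda')^3}{G_0}\,\bigl(\Lambda(\xi)-\Lambda\bigr)
 \prod_{x\in\CC}\bigl(\Lambda-\Lambda(x)\bigr)^{\ord_x(G_0)}\Bigr)^{1/2}
\]
has a holomorphic branch on the inner sheet that is positive on $(-\infty,\xi)$. Define $\delta=\delta(\delta_0,\xi)$ by
\begin{equation}\label{eq:mirror-map}
 c\cdot\delta=C,\qquad
 \alpha\cdot\delta=-\frac1{2\pi\iu}\oint M\,(\alpha\cdot\Psi_0)\,\dd x
 \quad\text{whenever }\alpha\cdot c=0 .
\end{equation}
Then the following statements hold.
\begin{enumerate}
\item The map $(\delta_0,\xi)\mapsto\delta$ is a bijection from $\{c\cdot\delta_0=0,\ \xi>u(\delta_0)\}$ onto $\D$.
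\item As $\xi\downarrow u$, the point $\delta$ converges to a point of $\partial\D$.
\item The potential is given by
$\displaystyle\ \partial_s\Phi(\delta,1)=\frac1{4\pi\iu}\oint\Lambda^2M\varphi_0\,\dd x$.
\end{enumerate}
The integrals run over a positively oriented Jordan curve in the inner sheet that encloses the spectrum of $\E_0$. The functions $\varphi_0$ and $\alpha\cdot\Psi_0$ are continued to it from $x=\infty$ through its exterior.
\end{theorem}

The argument has three steps. First, the second structure connection of a surface has a rank-two quotient, and hence defines a projective structure with developing map $\tau$. Turning on $s$ brings one new branch point $b$ of $\tau$ in from infinity. Second, there is a vector field on the Frobenius manifold along which $\tau$ evolves by Loewner's equation, driven by $b$. Positivity of the invariants and the Hodge index theorem show that its integral curves fill the domain of convergence, and that they leave it exactly when $b$ meets an eigenvalue of the Euler multiplication. Third, the solutions of Loewner's equation assemble into the map $\Lambda$. For the four surfaces in Theorem~\ref{thm:main}, the function $\tau_0$ inverts a modular function, and the limiting welded surface can be drawn in the plane.

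We use the second structure connection and twisted periods of Dubrovin \cite{Du1,Du2}. Guzzetti \cite{Gu} studied the singularity $x_0$ in canonical coordinates. Milanov \cite{Mi} inverted a different period map of $\PP^2$ as a Taylor series around the small quantum cohomology. The work closest to our geometric picture is that of Eremenko and Gabrielov \cite{EG}. They describe real solutions of Painlev\'e VI by circular polygons with a moving slit, and show that the special points of a solution correspond to circular quadrilaterals. They assume four real singular points and do not consider flat coordinates or GW invariants. Attaching a slit sphere to a projective structure is known as bubbling \cite{CDF}, a relative of grafting \cite{Go}. Loewner equations appear in the theory of dispersionless hierarchies in the work of Gibbons and Tsarev \cite{GT}.

\subsection{Plan of the paper}

Section~\ref{sec:periods} sets up the periods. Section~\ref{sec:flow} constructs the flow and determines its global behavior. Section~\ref{sec:welding} proves Theorem~\ref{thm:welding}. Section~\ref{sec:constants} proves Theorem~\ref{thm:main}, and deduces a hypergeometric formula for Kontsevich's numbers and the growth constant for rational space curves through points.

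\section{Euler multiplication and periods}\label{sec:periods}

\subsection{The Frobenius manifold}

For a general $X$ in its deformation class, $N_\beta$ counts irreducible rational curves \cite{GP,Va}. Hence $N_\beta\geq0$, and $N_\beta\neq0$ only if $\beta$ is nef or is the class of a $(-1)$-curve. The classes with $N_\beta\ne0$ span $H^2$, and they satisfy $\lVert\beta\rVert=O(d)$ because $c$ is ample. Moreover $\rho>0$ by \cite[Corollary~5.9]{Ir}. It follows that $\rho$ is continuous, that
\[
 \U=\{(\delta,s):0\leq s<\rho(\delta)\}
\]
is open in $H^2(X,\R)\times[0,\infty)$, and that its part $s>0$ is convex in the coordinates $(\delta,\log s)$.

Let $p$ be the point class and $\eta$ the Poincar\'e pairing; for $\alpha\in H^2$ we write $\alpha\cdot v=\eta(\alpha,v)$. Let $*$ be the quantum product at $\delta+sp$, and let $\mu$ act by $-1,0,1$ on $H^0,H^2,H^4$. The Euler field is $c-sp$. Multiplication by it is the operator
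\begin{equation}\label{eq:E}
 \E\one=c-sp,\qquad
 \E\alpha=(m\cdot\alpha)\one+R\alpha+(c\cdot\alpha)p,\qquad
 \E p=\ell\,\one+m,
\end{equation}
where $\alpha\in H^2$ and
\[
 \alpha'\cdot R\alpha=\partial_\alpha\partial_{\alpha'}\Phi,\qquad
 m\cdot\alpha=2\partial_\alpha\partial_s\Phi,\qquad \ell=3\partial_s^2\Phi .
\]
For $a\in H^2\oplus\R p$, homogeneity gives the standard identity \cite{Du1}
\begin{equation}\label{eq:dE}
 \partial_a\E=(a*)+[a*,\mu].
\end{equation}
The WDVV equations say that all quantum multiplications commute.

\subsection{Normalized periods}

Consider the system
\begin{equation}\label{eq:system}
 (\lambda-\E)I'=-\mu I,
\end{equation}
where the prime is $\partial_\lambda$. For a solution $I$ put $\varphi=\eta(\one,I)$ and $\chi=\eta(p,I)$, so that $-\mu I=\chi\one-\varphi p$. Then
\begin{equation}\label{eq:2by2}
 \varphi'=G\chi-G^{(1)}\varphi,\qquad \chi'=G^{(1)}\chi-G^{(2)}\varphi,
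\end{equation}
where $G$, $G^{(1)}$, $G^{(2)}$ are the values of $\eta(v,(\lambda-\E)^{-1}v')$ at $(v,v')=(\one,\one)$, $(\one,p)$, $(p,p)$. By \eqref{eq:E},
\begin{equation}\label{eq:G}
 G=-s\lambda^{-2}+k\lambda^{-3}+O(\lambda^{-4}),\qquad
 G^{(1)}=\lambda^{-1}+O(\lambda^{-3}),\qquad G^{(2)}=O(\lambda^{-2}).
\end{equation}

\begin{lemma}\label{lem:periods}
There are unique solutions $I,\tilde I$ of \eqref{eq:system} such that, as $\lambda\to+\infty$,
\begin{gather*}
 I=p/\lambda+O(\lambda^{-2}),\qquad
 \tilde I=\lambda\one+c\log\lambda-\delta-sp+o(1),\\
 \tilde\varphi=-s+(k\log\lambda-c\cdot\delta)/\lambda+o(\lambda^{-1}).
\end{gather*}
Both satisfy $\partial_aI=-a*I'$ for $a\in H^2\oplus\R p$. Put $\tau=\tilde\varphi/\varphi$ and $\Psi=\varphi\tilde I-\tilde\varphi I$. Then $\varphi\tilde\chi-\tilde\varphi\chi=1$ and $\tau'=G/\varphi^2$. Furthermore,
\begin{equation}\label{eq:expansions}
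\begin{aligned}
 \varphi&=\lambda^{-1}+2(\partial_s\Phi)\lambda^{-3}+O(\lambda^{-4}),\\
 \tau&=k\log\lambda-s\lambda-c\cdot\delta+O(\lambda^{-1}),\\
 \alpha\cdot\Psi&=-(\alpha\cdot\delta)\lambda^{-1}+O(\lambda^{-2})\qquad(\alpha\cdot c=0),
\end{aligned}
\end{equation}
and the three remainders are holomorphic at infinity.
\end{lemma}

\begin{proof}
The point $\lambda=\infty$ is a regular singularity with growth exponents $1,0,-1$. Solutions are therefore convergent series in $\lambda^{-1}$ with coefficients polynomial in $\log\lambda$, and they may be chosen analytic in the parameters. A basis consists of $I$, the constant vectors in $H^2$, and a solution $\tilde I\sim\lambda\one$. For the last one, \eqref{eq:system}--\eqref{eq:G} give
\[
 \tilde\chi=\lambda+O(\lambda^{-1/2}),\qquad
 \tilde I'=\one+c/\lambda+O(\lambda^{-3/2}),\qquad
 (\lambda\tilde\varphi)'=-s+k/\lambda+O(\lambda^{-3/2}).
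\]
Adding a constant vector and a multiple of $I$ achieves the normalization in exactly one way.

By \eqref{eq:dE}, if $J$ is a family of solutions of \eqref{eq:system}, then so is $\partial_aJ+a*J'$. For $J=I$ this solution is $O(\lambda^{-2})$, hence zero. For $J=\tilde I$ it is $o(1)$, hence a multiple of $I$. Its pairing with $\one$ is $\partial_a\tilde\varphi+\eta(a,\tilde I')=o(\lambda^{-1})$, so it vanishes as well.

The system \eqref{eq:2by2} is traceless. Thus $\varphi\tilde\chi-\tilde\varphi\chi$ is constant, its limit at infinity is $1$, and $\tau'=G/\varphi^2$. The coefficient of $\lambda^{-2}$ in $I$ is $\frac\ell3\one+\frac12m$. The coefficient of $\lambda^{-3}$ in $\varphi$ is then $\frac12c\cdot m-\frac13s\ell=2\partial_s\Phi$. This gives the first two expansions. Finally, the monodromy at infinity adds $2\pi\iu(c+kI)$ to $\tilde I$, and so adds $2\pi\iu\varphi c$ to $\Psi$. Hence $\alpha\cdot\Psi$ is single-valued when $\alpha\cdot c=0$, and the third expansion follows.
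\end{proof}

The functions $G_0,\varphi_0,\tau_0,\Psi_0$ of the introduction are $G,\varphi,\tau,\Psi$ at $(\delta_0,0)$, with the variable called $x$.

\section{The Loewner flow}\label{sec:flow}

\subsection{The branch point}

Let $(\delta,s)\in\U$ with $s>0$. The form $\alpha\cdot R\alpha$ is positive definite, and the intersection form has exactly one positive direction. Diagonalizing both, we see that $R$ has one eigenvalue $r_0>0$, with an eigenvector of positive square, and that its other eigenvalues are negative. Consequently
\begin{equation}\label{eq:hodge}
 \alpha\cdot(\lambda-R)^{-j}\alpha\geq\frac{\alpha\cdot\alpha}{(\lambda-r_0)^j}
 \qquad(\lambda>r_0,\ j\geq1).
\end{equation}
In particular $c\cdot(\lambda-R)^{-1}c$ decreases from $+\infty$ to $0$ on $(r_0,\infty)$, with nonzero derivative. Define $b>r_0$, $\theta\in H^2$ and $Y\in\R$ by
\[
 c\cdot(b-R)^{-1}c=s,\qquad\theta=(b-R)^{-1}c,\qquad Y=b-m\cdot\theta.
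\]
Then $c\cdot\theta=s$ and $\theta\cdot\theta>0$, and \eqref{eq:E} gives
\begin{equation}\label{eq:key}
 (b-\E)(\one+\theta)=Y\one.
\end{equation}

Write $b=b_0+k/s$ and $k\theta/s=c+s\gamma$. The equation for $b$ becomes
\[
 c\cdot(b_0-R)\bigl(k+s(b_0-R)\bigr)^{-1}c=0 .
\]
By the implicit function theorem, $b_0$ and $\gamma$ are analytic on all of $\U$, including $s=0$. Note that $c\cdot\gamma=0$.

\begin{lemma}\label{lem:Y}
For $s>0$ we have $Y>0$ and $\det(b-\E)=Y^2\det(b-R)$. Moreover $G(b)=0$ and $G'(b)<0$.
\end{lemma}

\begin{proof}
In the basis $(\one,p)$, the Schur complement of the block $\lambda-R$ in $\lambda-\E$ is
\begin{equation}\label{eq:schur}
 \begin{pmatrix}
 \lambda-m\cdot(\lambda-R)^{-1}c&-\ell-m\cdot(\lambda-R)^{-1}m\\
 s-c\cdot(\lambda-R)^{-1}c&\lambda-m\cdot(\lambda-R)^{-1}c
 \end{pmatrix}.
\end{equation}
At $\lambda=b$ it is upper triangular with both diagonal entries equal to $Y$. This gives the determinant. Only classes with $d\geq2$ contribute to $m$, so $m$ is nef. Since $\ell>0$, inequality \eqref{eq:hodge} shows that the upper right entry is negative.

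Suppose that $Y=0$. Then $\ker(b-\E)$ is the line spanned by $e=\one+\theta$. It is an ideal, so $e*e$ is a multiple of $e$. As $\eta(e,\one)=0$, we get $\theta\cdot\theta=\eta(e*e,\one)=0$, a contradiction. Thus $Y\neq0$, and $Y>0$ because $Y\sim k/s$ as $s\to0$. Inverting \eqref{eq:schur} gives $G(b)=0$ and $G'(b)=-\theta\cdot\theta/Y^2$.
\end{proof}

\subsection{Transport of the periods}

Define
\begin{equation}\label{eq:V}
\begin{aligned}
 V(\lambda)&=-\frac\lambda s+\frac k{s^2}\Bigl(\frac Y{b-\lambda}-1\Bigr)
 =\frac{\lambda^2-b_0\lambda-m\cdot(c+s\gamma)}{k+s(b_0-\lambda)},\\
 \nu(\lambda)&=\frac1s-\frac k{s^2(b-\lambda)}=\frac{b_0-\lambda}{k+s(b_0-\lambda)}.
\end{aligned}
\end{equation}
The right-hand expressions are regular at $s=0$. By \eqref{eq:key}, $V(\E)$ is quantum multiplication by $p+\gamma$. We call $\partial_s+\partial_\gamma$ the \emph{Loewner vector field} on $\U$.

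\begin{proposition}\label{prop:transport}
Let $D=\partial_s+\partial_\gamma+V\partial_\lambda$. Then
\[
 D\tau=0,\qquad D\varphi=\nu\varphi,\qquad
 D(\alpha\cdot\Psi)=\nu\,\alpha\cdot\Psi+\frac{s\,\alpha\cdot\gamma}{k+s(b_0-\lambda)}
 \quad(\alpha\cdot c=0).
\]
Along an integral curve of the Loewner vector field, the eigenvalues of $\E$ satisfy
\begin{equation}\label{eq:loewner}
 \frac{\dd\lambda}{\dd s}=V(\lambda).
\end{equation}
\end{proposition}

\begin{proof}
Lemma~\ref{lem:periods} and \eqref{eq:key} give
\[
 DI=\bigl(V(\lambda)-V(\E)\bigr)I'=Q*(\chi\one-\varphi p),\qquad
 Q=-\frac\one s+\frac{k(\one+\theta)}{s^2(b-\lambda)},
\]
and likewise for $\tilde I$. We have $\eta(\one,Q)=0$ and $\eta(p,Q)=-\nu$. Hence $D\varphi=\nu\varphi$ and $D\tilde\varphi=\nu\tilde\varphi$, so $D\tau=0$. Using $\varphi\tilde\chi-\tilde\varphi\chi=1$, we also get $D\Psi=\nu\Psi+Q$. Pairing with $\alpha$ gives the third formula.

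By \eqref{eq:dE}, along an integral curve
\begin{equation}\label{eq:closed}
 \frac{\dd\E}{\dd s}=V(\E)+[V(\E),\mu],\qquad\frac{\dd\delta}{\dd s}=\gamma.
\end{equation}
Therefore $\frac{\dd}{\dd s}\Tr\E^j=j\Tr\bigl(\E^{j-1}V(\E)\bigr)$. This is an analytic differential equation for the characteristic polynomial, because $b$ is never an eigenvalue. A monic polynomial whose roots obey \eqref{eq:loewner} solves the same equation, and uniqueness gives the last assertion.
\end{proof}

\subsection{Global behavior}

\begin{proposition}\label{prop:global}
Every point of $\U$ lies on exactly one integral curve of the Loewner vector field starting at $s=0$. Each such curve is defined on a bounded interval $[0,s_*)$. As $s\uparrow s_*$, it converges to a point $(\delta_*,s_*)$ with $s_*=\rho(\delta_*)$, the operator $\E$ has a finite limit, and $Y\to0$.
\end{proposition}

\begin{proof}
By homogeneity, the substitution $(\delta,s)\mapsto(\delta+c\log s,1)$, $t=k\log s$, turns the integral curves into solutions of $\dd\delta/\dd t=\theta$ in $\D$. We work at $s=1$ until the last step, and write $n_\beta=N_\beta e^{\delta\cdot\beta}/(d-1)!$.

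\emph{The class $\theta$ is ample.} Let $W\geq0$ be an upper bound for $n_\beta$ on the $(-1)$-curves. If $\alpha$ is nef and $Z$ is an irreducible curve, then
\[
 Z\cdot R\alpha=\sum_\beta n_\beta(\beta\cdot\alpha)(\beta\cdot Z)\geq-W\,Z\cdot\alpha,
\]
since a negative term occurs only when $\beta=Z$ is a $(-1)$-curve. Thus $R+W$ preserves the nef cone. For large $W$ the series $\sum_{j\ge0}(R+W)^jc/(b+W)^{j+1}$ converges to $\theta$, so $\theta$ is nef. For every admissible $W$, the identity $(b+W)\theta=c+(R+W)\theta$ now yields
\begin{equation}\label{eq:ample}
 \beta\cdot\theta\geq\frac d{b+W}\qquad\text{whenever }N_\beta\neq0.
\end{equation}
In particular all $n_\beta$ are nondecreasing in $t$. Since $c\cdot\theta=1$, the class $\theta$ stays in a compact slice of the nef cone. Pairing $(b-R)\theta=c$ with $c$ gives
\begin{equation}\label{eq:bY}
 b=k+\sum_\beta n_\beta\,d\,(\beta\cdot\theta),\qquad
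 Y=k-\sum_\beta n_\beta(d-2)(\beta\cdot\theta).
\end{equation}

\emph{Backward time.} As $t$ decreases, the solution remains in $\D$, and $b$ and $W$ remain bounded. By \eqref{eq:ample}, $R$ decays exponentially, and hence so does $\theta-c/k$. Therefore $\delta-tc/k$ converges as $t\to-\infty$. In the original coordinates the curve reaches $s=0$, which proves the first assertion.

\emph{Forward time is finite.} If $X\neq\PP^1\times\PP^1$, let $H$ be the pull-back of a line under a birational morphism to $\PP^2$. Then $N_{nH}=N_{0,n}$, so $H\cdot\delta\leq x_0$ on $\D$. On the other hand $H\cdot\theta$ has a positive lower bound, by the Hodge index theorem and compactness. If $X=\PP^1\times\PP^1$, no class has $d=1$. Then $Y>0$ and \eqref{eq:bY} bound $n_{c/2}$, which grows like $e^{t/2}$. In both cases the solution exists only up to a finite time. Since $\theta$ is bounded, it converges to a point of $\partial\D$.

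\emph{The limit of $\E$.} Only finitely many classes with $N_\beta\ne0$ have $d\leq2$. Hence $Y>0$ and \eqref{eq:bY} bound $\sum_{d\geq3}n_\beta(d-2)(\beta\cdot\theta)$, and then also $b$. By \eqref{eq:ample}, $\sum n_\beta d^2$ is bounded. As the $n_\beta$ are monotone, all entries of $\E$ converge, and so do $b$, $\theta$ and $Y$.

\emph{The limit of $Y$.} Return to the coordinates $(\delta,s)$, and suppose that the limit of $Y$ is nonzero. The right-hand sides of \eqref{eq:closed} are then analytic functions of $(\E,s)$ near the limit point. So the solution extends beyond $s_*$ and depends analytically on its initial point $\delta_0\in H^2(X,\R)$.

We claim that $\partial\delta/\partial\delta_0$ is still invertible at $s_*$. Indeed, it solves a linear equation with coefficient $\partial\gamma/\partial\delta$, and
\[
 \partial_\alpha\theta=(b-R)^{-1}\bigl((\partial_\alpha R)\theta-(\partial_\alpha b)\theta\bigr),\qquad
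 \partial_\alpha b=\frac{\theta\cdot(\partial_\alpha R)\theta}{\theta\cdot\theta}.
\]
Here $(\partial_\alpha R)\theta$ is the $H^2$-component of $\theta*\alpha=Y(b-\E)^{-1}\alpha-\alpha$, which is bounded. This proves the claim.

Thus $\E$, and in particular $\partial_s^2\Phi$, continues analytically to a neighborhood of $(\delta_*,s_*)$. This contradicts Pringsheim's theorem for the power series $\partial_s^2\Phi(\delta_*,s)$, whose coefficients are nonnegative.
\end{proof}

\section{Conformal welding}\label{sec:welding}

Fix the integral curve starting at $(\delta_0,0)$, where $c\cdot\delta_0=0$. Then $c\cdot\delta=0$ along the curve. A subscript $s$ will denote the value at time $s$. By a \emph{path} we mean a solution of \eqref{eq:loewner} that avoids $b(s)$. The function $\tau$, regarded as a map to $\PP^1$, is constant along paths.

For $s>0$, equation \eqref{eq:loewner} takes the chordal form
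\[
 \frac{\dd(s\lambda)}{\dd s}=\frac ks\Bigl(\frac Y{b-\lambda}-1\Bigr),\qquad Y>0.
\]
We record three consequences.
\begin{enumerate}
\item[(P1)] The quantity $|\Im(s\lambda)|$ is nondecreasing. Hence a nonreal path stays nonreal and exists up to and including $s_*$.
\item[(P2)] For two real paths on the same side of $b$, the distance $s|\lambda_1-\lambda_2|$ is nondecreasing. At a time in $(0,s_*)$, a real path can end only by reaching $b$.
\item[(P3)] At each time $s_1\in(0,s_*)$ exactly one real path arrives at $b$ from the left and one from the right, and none leaves $b$.
\end{enumerate}
To see (P3), put $y=b-\lambda$. Then $y\,\dd y/\dd s=-kY/s^2+O(y)$. Taking $y$ as the independent variable gives a regular equation near $(0,s_1)$, whose solution through that point is $s=s_1-\kappa y^2+O(y^3)$ with $\kappa>0$. This also shows that the arrival time depends continuously on the path, and that $\dd(y^2)/\dd s$ is bounded for small complex $y$.

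\begin{lemma}\label{lem:inner}
The operator $\E_0$ has a real eigenvalue. Let $u$ be the largest one, and let $g_s(x)$ be the path with $g_0(x)=x$. Then $b(s)-g_s(u)\to0$ as $s\uparrow s_*$. For $x\notin(u,\infty)$ the path exists on $[0,s_*)$. For $x>u$ it reaches $b$ at a time $\sigma(x)$, and $\sigma:(u,\infty)\to(0,s_*)$ is a decreasing homeomorphism.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:Y} and Proposition~\ref{prop:global}, some eigenvalue approaches $b$ as $s\uparrow s_*$. Eigenvalues move along paths, so by (P1) this eigenvalue is real for all $s$. Real paths starting at $s=0$ keep their order and lie to the left of $b$, because $b\to+\infty$ as $s\to0$. This proves the first three assertions.

If $x>u$, then (P2) prevents $g_s(x)$ from staying between $g_s(u)$ and $b(s)$ until $s_*$. So $\sigma(x)<s_*$. By (P3), $\sigma$ is continuous and strictly decreasing. Continuous dependence on initial values gives $\sigma(x)\to s_*$ as $x\downarrow u$. Finally, \eqref{eq:V} gives $V(\lambda)\geq\lambda^2/(2k)$ for large $\lambda<b$, so $\sigma(x)\leq2k/x$ for large $x$.
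\end{proof}

We call these paths \emph{inner}, and write $\xi(s)=\sigma^{-1}(s)$. A second family of paths comes in from infinity.

\begin{lemma}\label{lem:outer}
The function $\tau_0$ is finite and has positive derivative on $(u,\infty)$. For each $\zeta\in\CC$ there is a path $\hat g_s(\zeta)$ on which $\tau=\zeta$ and which tends to infinity as $s\to0$. It depends holomorphically on $\zeta$, and for $s<s_*$ it exists at time $s$ exactly when $\zeta\notin[\tau_0(\xi(s)),\infty)$. It is real exactly when $\zeta$ is real, and every real path to the right of $b$ is of this form.
\end{lemma}

\begin{proof}
Let $\zeta$ range over a compact set and let $s$ be small. By \eqref{eq:expansions}, $\Re\tau_s'<0$ on the half-plane $\Re\lambda>3k/s$, so $\tau_s$ is injective there. With $z=s\lambda$, the equation $\tau_s(\lambda)=\zeta$ reads
\[
 z-k\log z=k\log(1/s)-\zeta+O(s).
\]
Rouch\'e's theorem gives a solution in the disc $|z-k\log(1/s)|<\frac k2\log(1/s)$. Call the corresponding value $\lambda=\hat g_s(\zeta)$. It is a path because $D\tau=0$, and we continue it by \eqref{eq:loewner}. By uniqueness, it is real exactly when $\zeta$ is.

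By (P3), a real path to the right of $b$ can be followed back to arbitrarily small $s$. For such $s$, the function $\tau_s$ is finite and decreasing on $(b,\infty)$. Hence the path equals $\hat g_s(\zeta)$ for some real $\zeta$.

Apply this to the path that arrives at $b$ from the right at time $\sigma(x)$. Since $\varphi$ and $\tilde\varphi$ have no common zero, $\tau$ is continuous with values in $\PP^1$, so it has the same value on the two arriving paths. Thus $\tau_0(x)$ is finite, and the path from the right is $\hat g_s(\tau_0(x))$. Shortly before time $\sigma(x)$ we have
\[
 \tau_0'(x)=\tau_s'(g_s(x))\,g_s'(x)>0,
\]
because $G'(b)<0$. So the paths that have reached $b$ by time $s$ are those with $\zeta\in[\tau_0(\xi(s)),\infty)$.
\end{proof}

When $\tau_0(u+)$ is finite, let $\Sigma_*$ denote the surface obtained by gluing $\CC\setminus[u,\infty)$ to $\CC\setminus[\tau_0(u+),\infty)$ as before, but without the tip.

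\begin{proposition}\label{prop:weld}
For $0<s<s_*$, the maps $g_s$ and $\hat g_s$ combine to a biholomorphism $\Sigma_{\xi(s)}\to\CC$. If $\tau_0(u+)$ is finite, then at $s=s_*$ they combine to an injective holomorphic map $\Sigma_*\to\CC\setminus\{b(s_*)\}$.
\end{proposition}

\begin{proof}
For $s<s_*$ the two maps are defined on the two sheets by Lemmas~\ref{lem:inner} and~\ref{lem:outer}. They are also defined at $s_*$, and omit $b(s_*)$. For nonreal points this is (P1). For a real point of either sheet, there is another such path between its path and $b$, and (P2) applies.

We check that the maps match along the seam. Fix $x_1>u$ and put $s_1=\sigma(x_1)$. For $s$ near $s_1$, choose a real increasing local coordinate $v$ at $b(s)$ in which
\[
 \tau_s=\tau_0(\xi(s))-v^2.
\]
Since $\dd(y^2)/\dd s$ is bounded, the paths $g_s(x)$ and $\hat g_s(\zeta)$ lie in this chart, as long as they exist, whenever $(x,\zeta,s)$ is close to $(x_1,\tau_0(x_1),s_1)$. There they are given by
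\[
 v=-\sqrt{\tau_0(\xi(s))-\tau_0(x)},\qquad v=+\sqrt{\tau_0(\xi(s))-\zeta},
\]
with principal square roots; the signs are fixed by the real paths. These formulas define a single holomorphic function on the part of $\Sigma_{\xi(s)}$ lying over a neighborhood of $x_1$. At $s=s_1$ this takes care of the tip. For $s$ slightly larger than $s_1$, the two seam points over $x_1$ have nonreal images. By (P1), neighborhoods of these images are carried holomorphically to all later times, including $s_*$. So the maps match along the whole seam.

Distinct paths are disjoint, so the combined map is injective off the seam. It is open, and hence injective everywhere.

To prove surjectivity for $s<s_*$, it suffices to show that $\Sigma_{\xi(s)}$ is conformally a plane. For large $r$, the arc $\Re\tau_0=r$ near infinity on the inner sheet and the arc $|\zeta|=r$ on the outer sheet form a closed curve. Use the metric $|\dd\tau_0|$ on the inner sheet and $|\dd\zeta|$ on the outer sheet. Then this curve has length $2\pi(k+r)$, and the function $r$ has unit gradient. Since $\int^\infty\dd r/(k+r)=\infty$, the end of the surface has infinite modulus.
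\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:welding}]
Let $s=\sigma(\xi)$, and let $\Lambda$ be $s$ times the map of Proposition~\ref{prop:weld}. By \eqref{eq:expansions}, it satisfies \eqref{eq:outer} with $C=k\log s$.

Integrating Proposition~\ref{prop:transport} along inner paths gives
\begin{equation}\label{eq:integrated}
 \tau_s\circ g_s=\tau_0,\qquad\varphi_s\circ g_s=U\varphi_0,\qquad
 (\alpha\cdot\Psi_s)\circ g_s=U\,\alpha\cdot\Psi_0+U_\alpha.
\end{equation}
Here $U$ and $U_\alpha$ are holomorphic on the inner sheet, and $U$ has no zeros and is positive on the real axis. Since $G=\varphi^2\tau'$, it follows that
\begin{equation}\label{eq:Gtransport}
 (G_s\circ g_s)\,g_s'=U^2G_0 .
\end{equation}
The divisor of $G_0$ on $\CC$ has degree $-3$ and lies in the inner sheet. The divisor of $G_s$ on $\CC$ has degree $-2$. All poles of $G_s$ lie in the image of $g_s$, whereas the zero $b$ does not. Comparing degrees and using \eqref{eq:G}, we obtain
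\[
 s^{-3}G_s=\bigl(\Lambda(\xi)-\Lambda\bigr)\prod_x\bigl(\Lambda-\Lambda(x)\bigr)^{\ord_x(G_0)}
 =-\Lambda^{-2}+k\Lambda^{-3}+\cdots.
\]
The second coefficient gives \eqref{eq:normalization}. Condition \eqref{eq:outer} fixes the scale of $\Lambda$, and \eqref{eq:normalization} fixes its origin, so $\Lambda$ is unique. By \eqref{eq:Gtransport}, $M=Ug_s'$.

At each time between $0$ and $s$, the image of the contour is a Jordan curve enclosing the spectrum of $\E$. So \eqref{eq:integrated} holds for the branches continued from infinity. The term $U_\alpha$ contributes nothing by Cauchy's theorem, and \eqref{eq:expansions} gives
\[
 -\frac1{2\pi\iu}\oint M\,(\alpha\cdot\Psi_0)\,\dd x=\alpha\cdot\delta(s),\qquad
 \frac1{4\pi\iu}\oint\Lambda^2M\varphi_0\,\dd x=s^2\,\partial_s\Phi(\delta(s),s).
\]
Hence \eqref{eq:mirror-map} defines the point $\delta=\delta(s)+c\log s$, and (3) follows from homogeneity. The map $(\delta,s)\mapsto\delta+c\log s$ identifies $\{(\delta,s)\in\U:s>0,\ c\cdot\delta=0\}$ with $\D$. Statements (1) and (2) therefore follow from Proposition~\ref{prop:global} and Lemma~\ref{lem:inner}.
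\end{proof}

\section{The growth constants}\label{sec:constants}

Let $X$ be one of the four surfaces in Theorem~\ref{thm:main}, and take $\delta_0=0$. The classes fixed by the automorphism group of $X$ are the multiples of $c$. Hence $\gamma=0$ along $\delta=0$, the integral curve is $s\mapsto(0,s)$, and $s_*=\rho(0)$.

\subsection{The mirror maps}

Put $A_j=\sum_{d=j}N_\beta$. By \eqref{eq:E}, the characteristic polynomial of $\E_0$ on the span of $\one,c,p$ is
\[
 P(x)=x^3-\frac{A_1}kx^2-8A_2x-3kA_3,
\]
and $G_0=k/P$. Eliminating $\chi$ from \eqref{eq:2by2} gives
\begin{equation}\label{eq:beukers}
 (P\varphi')'+x\varphi=0.
\end{equation}
These are Picard--Fuchs equations of Beauville's families of elliptic curves \cite{Bea}, and their modular parametrizations are classical \cite{Beu,Za}. Namely, put $q=e^{2\pi\iu\omega}=e^{-\tau_0/k}$. Then $\omega\mapsto x$ is the universal covering $\HH\to\CC\setminus P^{-1}(0)$, with the following deck group.
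\[
\begin{array}{c|c|c|c}
 k&(A_1,A_2,A_3)&P&\text{group}\\ \hline
 9&(0,0,1)&x^3-27&\Gamma_0(9)\\
 8&(0,2,0)&x(x^2-16)&\Gamma_0(8)\\
 6&(6,3,2)&(x-6)(x+2)(x+3)&\Gamma_0(6)\\
 5&(10,5,5)&(x+3)(x^2-5x-25)&\Gamma_1(5)
\end{array}
\]
Let $u_1=u,u_2,u_3$ be the roots of $P$, in decreasing order when $k\neq9$.

\begin{lemma}\label{lem:modular}
We have $\tau_0(u+)=0$. For $k=5,6,8$, the function $T=\tau_0/2\pi$ maps $\HH$ conformally onto $\Omega_k\cap\HH$. For $k=9$, the function $T=\tau_0/6\pi$ maps
\[
 B=\{x\in\HH:|x-3|>3\sqrt3\}
\]
conformally onto $\Omega_9\cap\HH$.
\end{lemma}

\begin{proof}
In each case $T$ is a branch of the inverse of a universal covering by the half-plane $\Re T>0$. It sends fixed curves of anticonformal involutions of $\CC\setminus P^{-1}(0)$ to hyperbolic geodesics. Since $\tau_0=k\log x+O(1/x)$, the ray $(u,\infty)$ goes to $(0,\infty)$, and the real axis near $-\infty$ goes into the line $\Im T=h_k$.

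For $k\neq9$, the image of $\HH$ is therefore an ideal quadrilateral with vertices $\infty$, $0$, $\iu a$ and $k\iu/2$, for some $a$. The reflections in the two sides through $0$ compose to a generator of the stabilizer of that cusp. In each of the three groups this stabilizer is generated by $\omega\mapsto\omega/(k\omega+1)$. As $\omega=\iu T/k$, this forces $a=2$.

For $k=9$, the reflection in the circle $|x-3|=3\sqrt3$ fixes $3e^{\pm2\pi\iu/3}$ and exchanges $3$ with $\infty$. So all four sides of $B$ go to geodesics. The ray from $3e^{2\pi\iu/3}$ to infinity along $\arg x=2\pi/3$ lies in $B$ and goes to the line $\Im T=1$. Thus the vertex $3e^{2\pi\iu/3}$ goes to $\iu$. The two circular sides go to the geodesics from $\iu$ perpendicular to $\Im T=0$ and to $\Im T=\frac32$. These lie on $|T|=1$ and $|T-\frac{3\iu}2|=\frac12$.
\end{proof}

\subsection{The limiting surface}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
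Let $\Lambda:\Sigma_*\to\CC$ be $s_*$ times the map of Proposition~\ref{prop:weld}, and put $\Lambda_j=\lim_{s\uparrow s_*}sg_s(u_j)$. The map $\Lambda$ is injective, commutes with complex conjugation, and omits $\Lambda_1=s_*b(s_*)$. Passing to the limit in \eqref{eq:normalization} gives
\begin{equation}\label{eq:sum}
 \Lambda_2+\Lambda_3=-k.
\end{equation}
Since $\E$ has a finite limit, \eqref{eq:expansions} also holds at $s_*$. By Lemma~\ref{lem:outer}, large positive values of $\Lambda$ are taken on the negative axis of the outer sheet, and there
\begin{equation}\label{eq:limit}
 \zeta=k\log\Lambda-\Lambda-k\log s_*+O(\Lambda^{-1}).
\end{equation}
Let $\Sigma^+\subset\Sigma_*$ be the union of the upper half of the inner sheet, the lower half of the outer sheet, and the seam between them.

Suppose first that $k\neq9$. Extend $T$ to the outer sheet as $\zeta/2\pi$. By Lemma~\ref{lem:modular}, it identifies $\Sigma^+$ with $\Omega_k$. Let $f:\HH\to\Omega_k$ be conformal with $f(\infty)=\infty$. By Schwarz reflection, $\Lambda\circ f$ extends to an injective holomorphic function on $\CC\setminus\{w_1\}$. It is unbounded as $w\to+\infty$, hence affine, and it is real and increasing. Choose the variable $w$ so that
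\[
 \Lambda=k\bigl(w-\tfrac12\bigr).
\]
Then \eqref{eq:sum} is the condition $w_2+w_3=0$. Since $\zeta=k\pi f/h_k$, formula \eqref{eq:limit} becomes
\begin{equation}\label{eq:final}
 \frac\pi{h_k}f(w)=\log w-w+\frac12+\log\frac k{s_*}+o(1).
\end{equation}
So $f=f_k$, and \eqref{eq:rho} follows.

Now let $k=9$, and extend $T$ as $\zeta/6\pi$. By Lemma~\ref{lem:modular}, the reflection of the inner sheet in $|x-3|=3\sqrt3$ acts on the seam by $T\mapsto1/T$. It therefore combines with the map $T\mapsto1/\overline T$ of the outer sheet to an anticonformal involution of $\Sigma^+$. The function $T$ identifies one side of its fixed curve with $\Omega_9$.

Let $f:\HH\to\Omega_9$ be conformal with $f(\infty)=\infty$, and substitute
\[
 w=w_0+\frac L4\Bigl(z+\frac1z\Bigr),\qquad w_0=\frac{w_1+w_3}2,\quad L=w_1-w_3.
\]
This maps $\{z\in\HH:|z|>1\}$ onto $\Omega_9$ and sends the unit semicircle to the fixed curve. Reflecting in the unit circle and in the real axis, we obtain a biholomorphism $\CC\setminus\{0\}\to\Sigma_*$. As before, $\Lambda$ is affine in $z$, so $\Lambda=\Lambda_1+rz$ with $r>0$. Rescale $w$ so that $r=9L/4$, and translate it so that $w_0+w_2=0$. The latter is condition \eqref{eq:centering}.

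The points $u_2,u_3$ correspond to the two conjugate points of $|z|=1$ at which $w=w_2$. Hence
\[
 |\Lambda_2-\Lambda_1|=r,\qquad\Lambda_2+\Lambda_3=2\Lambda_1+9(w_2-w_0).
\]
By \eqref{eq:sum}, $\Lambda_1=9w_0-\frac92$, and so $\Lambda=9(w-\frac12)+O(1/w)$. Thus \eqref{eq:final} holds again. This proves \eqref{eq:rho} for $k=9$, and the formula for $x_0=3\log\rho(0)$.

It remains to compute $A$. At the point $(c\log s_*,1)$, the limiting operator $\E$ has eigenvalues $\Lambda_1,\Lambda_2,\Lambda_3$. With $F$ and its derivatives evaluated at $x_0$, formula \eqref{eq:E} gives
\[
 \det(\lambda-\E)=(\lambda-b)(\lambda^2+\ell)+(3\lambda-6F''+2F')^2,
\]
where $b=9+F''$ and $\ell=27F''-27F'+6F$. Since $b=\Lambda_1$ is a root, $27+2F'-3F''=0$. Differentiating at $\lambda=b$, we find
\[
 r^2=(\Lambda_1-\Lambda_2)(\Lambda_1-\Lambda_3)=b^2+\ell
 =\mathcal X+3(27+2F'-3F'')=\mathcal X.
\]
Now \eqref{eq:A} gives $A=4\sqrt{2/3}\cdot9L/4=3\sqrt6\,L$.
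\end{proof}

\subsection{Two consequences}

Expanding the flow at $s=0$ produces Kontsevich's numbers from a single hypergeometric series.

\begin{corollary}\label{cor:formal}
Let
\[
 \varphi_0(x)=\sum_{j\geq0}\frac{(3j)!}{j!^3}x^{-3j-1},
\]
and define $\tau_0=9\log x+O(x^{-1})$ by $\tau_0'=9/\bigl((x^3-27)\varphi_0^2\bigr)$. There is a unique series $h\in\lambda+s\,\Q[\lambda][[s]]$ such that, at each order in $s$,
\[
 \tau_0(h)=9\log\lambda-s\lambda+O(\lambda^{-1}),\qquad
 [\lambda^{-1}]\log\bigl(\lambda\varphi_0(h)\bigr)=0.
\]
For this series,
\[
 \sum_{n\geq1}N_{0,n}\frac{s^{3n-2}}{(3n-2)!}=\frac12\,[\lambda^{-2}]\log\bigl(\lambda\varphi_0(h)\bigr).
\]
\end{corollary}

\begin{proof}
The series $\varphi_0$ solves \eqref{eq:beukers} for $\PP^2$. By \eqref{eq:V}, $V$ and $\nu$ belong to $\Q[\lambda][[s]]$. So the Taylor series $h$ of $g_s^{-1}$ has the required form. By \eqref{eq:integrated}, $\tau_0(h)=\tau_s$, and $\log(\varphi_0(h)/\varphi_s)$ contains no negative powers of $\lambda$. The three identities now follow from \eqref{eq:expansions}. If two solutions first differ by $s^jK(\lambda)$, the first condition forces the polynomial $K$ to be constant, and the second forces $K=0$.
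\end{proof}

\begin{corollary}\label{cor:P3}
Let $N_n(\PP^3)$ be the number of rational curves of degree $n$ in $\PP^3$ through $2n$ general points. Then
\[
 \limsup_{n\to\infty}\Bigl(\frac{N_n(\PP^3)}{(2n)!}\Bigr)^{1/n}=\frac{e^{2C_8-1}}{64}.
\]
\end{corollary}

\begin{proof}
Brugall\'e and Georgieva \cite{BG} proved that
\[
 N_n(\PP^3)=\sum_{i+j=n,\ 0\le i<j}(j-i)^2N_{(i,j)},
\]
where $N_{(i,j)}$ are the invariants of $\PP^1\times\PP^1$. Hence $N_n(\PP^3)\leq n^2A_{2n}$, and $N_n(\PP^3)\geq A_{2n}/2$ for odd $n$. With $e_j=A_j/(j-1)!$, the WDVV equation on the span of $\one,c,p$ reads
\[
 64(d-1)(d-2)(d-3)\,e_d=\sum_{i+j=d}\bigl(i^2j^2+i(i-2)j^3\bigr)e_ie_j .
\]
As $e_1=0$, all terms are nonnegative, and the term $i=2$ gives $e_{d+2}\geq e_d/(8d)$. So restricting to odd $n$ does not change $\limsup e_{2n}^{1/n}=\rho(0)^{-2}$. Now apply \eqref{eq:rho}.
\end{proof}

\begin{remark}
The numerical values of the constants reported in \cite{GTX} correspond under \eqref{eq:x0} to $C_9\approx2.037$ and $w_1-w_3\approx11.65$. We do not claim that these conformal invariants can be written in terms of classical constants. The statements about positive genus concern only the plane, and are obtained by inserting \eqref{eq:x0} into \eqref{eq:GTX}.
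\end{remark}

\end{document}
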